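\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{art}[thm]{}
\newcommand{\Div}{{\rm div}}
\newcommand{\val}{{\rm val}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\Kb}{{\overline K}}
\newcommand{\Lb}{{\overline L}}
\newcommand{\Mb}{{\overline M}}
\newcommand{\Hb}{{\overline H}}
\newcommand{\Nb}{{\overline N}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\pdop}{{\mathbb P}}
\newcommand{\zdop}{{\mathbb Z}}
\newcommand{\rdop}{{\mathbb R}}
\newcommand{\cdop}{{\mathbb C}}
\newcommand{\Wcal}{{\mathscr W}}
\newcommand{\Zcal}{{\mathscr Z}}
\newcommand{\Ncal}{{\mathscr N}}
\newcommand{\Vcal}{{\mathscr V}}
\newcommand{\proof}{\noindent {\bf Proof: \/}}
\newcommand{\qed}{{ \hfill $\square$}}

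\title{The Bogomolov conjecture for torus torsors\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the subvarieties with dense small points in a torus torsor over an abelian variety, over a function field of any characteristic. This extends the theorems of Xie--Yuan and Luo--Yu, and it solves the geometric dynamical Bogomolov problem for the systems obtained by compactifying such torsors. We also show that the geometric dynamical Bogomolov conjecture of Gauthier and Vigny is false for general systems.
\end{abstract}

\section{Introduction}

Equidistribution of small points over function fields was established by Gubler \cite{Gu2} and Faber \cite{Fab} with the Bogomolov conjecture in view. For abelian varieties, that conjecture is now a theorem. The equidistribution theorem holds for all polarized dynamical systems, and so one would like to know which subvarieties of such a system have dense small points. We answer this for the systems built from abelian varieties and tori. We also show that the answer conjectured for general systems is incorrect.

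Let $K=k(B)$ be the function field of a normal projective variety $B$ of positive dimension over an algebraically closed field $k$. An ample class on $B$ gives weights $\mu(v)$ for the places $v$ of every finite extension of $K$ (\cite{Gu2}, 3.3). Let $A$ be an abelian variety over $\Kb$ with an even ample line bundle $L$. Let $\pi:E\to A$ be a torsor under a torus $T$, with a base point over $0$. A character $\chi$ of $T$ defines a rigidified line bundle $M_\chi$ on $A$, and a point $x\in E$ defines a non-zero vector $x^\chi$ in the fibre of $M_\chi$ at $\pi(x)$. We endow $M_\chi$ with its canonical metric. For a basis $\chi_1,\dots,\chi_r$ of the characters, the {\it canonical height} on $E(\Kb)$ is
$$\hat h(x):=\hat h_L(\pi(x))+\sum_{i=1}^r\sum_v\mu(v)\bigl|\log\|x^{\chi_i}\|_v\bigr|.$$
A subvariety $Z$ has {\it dense small points} if $\{x\in Z(\Kb)\mid \hat h(x)<\ve\}$ is dense in $Z$ for all $\ve>0$. This does not depend on $L$ or on the basis.

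We call an irreducible closed subvariety $Z$ of $E$ {\it special} if there are
\begin{itemize}
\item[(i)] a closed subgroup scheme $T'$ of $T$,
\item[(ii)] a $T/T'$-torsor $E_0$ over an abelian variety and a closed subvariety $Z_0$ of $E_0$, all defined over $k$,
\item[(iii)] an abelian variety $C$ over $\Kb$ and a $T/T'$-equivariant morphism $\varphi:E_0\times C\to E/T'$ which maps some point of $E_0(k)\times\{0\}$ to a point of height $0$,
\end{itemize}
such that $Z$ is the preimage of the closure of $\varphi(Z_0\times C)$. Our main result is the {\it geometric Bogomolov theorem for torus torsors}:

\begin{thm}\label{main}
An irreducible closed subvariety of $E$ has dense small points if and only if it is special.
\end{thm}

Over number fields, the Bogomolov conjecture is due to Ullmo \cite{Ul} and Zhang \cite{Zh} for abelian varieties and to David--Philippon \cite{DP} for semiabelian varieties. Over function fields, Gubler \cite{Gu1} treated totally degenerate abelian varieties. After work of Yamaki \cite{Ya} and of Cantat--Gao--Habegger--Xie \cite{CGHX}, the case of abelian varieties was completed by Xie and Yuan \cite{XY}. Their theorem is the case $T=1$ of Theorem \ref{main}, and it is an input to our proof.

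The closest earlier result is that of Luo and Yu \cite{LY} (see also \cite{Hu}). They reduced the case of semiabelian varieties, where all $M_\chi$ are algebraically trivial, to the abelian case. They also observed that one has to pass to a quotient by a stabilizer to define special subvarieties. A general torsor has no group law. We replace it by an argument with Chow coordinates.

Algebraically non-trivial torsors are the ones needed in dynamics. They give the higher dimensional analogues of power maps, Chebyshev polynomials and Latt\`es maps (see \cite{MYY}). Let $P$ be a normal projective toric variety for $T$. Then $X:=E\times^TP$ is a projective compactification of $E$.

\begin{thm}\label{dyn}
Let $\Phi$ be a polarized endomorphism of $X=E\times^TP$ which maps $E$ to $E$ and fixes the base point. Let $Z$ be an irreducible closed subvariety of $X$ meeting $E$. Then $Z$ has dense small points for the canonical height of $\Phi$ if and only if $Z\cap E$ is special. If $k=\overline{\mathbb F}_p$, then this holds if and only if the preperiodic points are dense in $Z$.
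\end{thm}

The boundary strata of $X$ are periodic and are again torus torsors. They contain periodic points (\cite{Fak}, Theorem 5.1). Hence Theorem \ref{dyn}, applied to an iterate, covers all subvarieties of $X$.

Gauthier and Vigny \cite{GV} proposed a {\it geometric dynamical Bogomolov conjecture} for all polarized endomorphisms $\Phi$ in characteristic $0$. It predicts that a subvariety with dense small points is {\it $\Phi$-special}. Roughly, this means that it is preperiodic, or comes from an isotrivial factor, for some endomorphism commuting with an iterate of $\Phi$ (see \ref{GV}). The commuting endomorphism, taken from \cite{GT}, accounts for the examples of Ghioca--Tucker--Zhang \cite{GTZ}. For split maps, see Mavraki--Schmidt \cite{MS}.

\begin{thm}\label{counter}
Let $k=\cdop$.
\begin{itemize}
\item[(a)] There is a polarized endomorphism $\Phi$ of a smooth projective threefold over $\Kb$ and a surface with dense small points which is not $\Phi$-special.
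\item[(b)] There is a polarized endomorphism of a smooth projective fivefold over $\Kb$ without isotrivial factors of positive dimension, and a surface with dense small points which has a dense orbit and contains no preperiodic point.
\end{itemize}
\end{thm}

Part (a) disproves the conjecture. Part (b) rules out the obvious substitute without commuting maps, namely that dense small points are explained either by dense preperiodic points or by an isotrivial factor of the orbit closure. Both examples lie over an isogeny of the kind used in \cite{GTZ}. We do not obtain a classification for general polarized endomorphisms; this problem remains open.

In \S 2, we collect the facts on heights. In \S 3, we deduce from the fundamental inequality of \cite{Gu2} that all non-zero Chow coordinates of the generic fibre of $Z$ have the same norm. In \S 4, we show that their ratios are therefore constant in a suitable sense, using canonical measures and Tate curves. Theorem \ref{main} is proved in \S 5, and the dynamical results in \S 6.

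\vspace{3mm}
\centerline{\it Terminology}

Varieties are taken over $\Kb$ unless stated otherwise. We replace $K$ by a finite extension over which the objects under discussion are defined; heights are not affected by this. An object obtained by base change from $k$ is called {\it constant} and keeps its name. We often write line bundles additively. An endomorphism $\Phi$ is {\it polarized} if $\Phi^*L_X\cong L_X^{\otimes q}$ for an ample $L_X$ and some $q>1$.

\section{Heights and canonical measures}

\begin{art}\rm\label{heights}
We use the heights and measures of \cite{Gu2}, \S\S 2--3. For an irreducible projective variety $Y$ of dimension $d$ and admissibly metrized line bundles $\Lb_0,\dots,\Lb_d$, the height is denoted by $(\Lb_0\cdots\Lb_d\cdot Y)$. For algebraic metrics, it is an intersection number on a model over $B$.

A semipositive admissible metric is a uniform limit of roots of semipositive algebraic metrics over finite extensions of $K$. Heights and Chambert-Loir's measures are continuous along such approximations (\cite{Gu2}, Propositions 2.6 and 3.4, Corollary 3.8). The measures vanish on proper closed subvarieties (\cite{CT}, \S 4).

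If $L_0$ is ample and $\Lb_0$ is semipositive, then the {\it fundamental inequality} (\cite{Gu2}, Proposition 5.11) states that
\begin{equation}\label{FI}
(\Lb_0^{d+1}\cdot Y)\leq (d+1)\deg_{L_0}(Y)\,e_1(Y,\Lb_0),
\end{equation}
where $e_1$ is the essential minimum.
\end{art}

\begin{art}\rm\label{canonical}
Canonical metrics on rigidified line bundles are compatible with tensor products and with pull-back by homomorphisms. The pull-back by a translation is, at every place, a constant multiple of a canonical metric. An ample line bundle is a translate of an even one, so its canonical metric is semipositive. For a constant line bundle on a constant abelian variety, the canonical metric comes from the constant model. We call it the {\it constant metric}.

For every rigidified $M$ on $A$, we have $|\hat h_M|\leq c\,(\hat h_L+\hat h_L^{1/2})$ with a constant $c$.
\end{art}

\begin{art}\rm\label{XY}
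Let $W$ be an irreducible closed subvariety of $A$ of dimension $w$. Then $\hat h_L(W):=(\Lb^{w+1}\cdot W)\geq 0$, with equality if and only if $W$ has dense small points (\cite{Gu1}, Corollary 4.4). By the theorem of Xie--Yuan (\cite{XY}, Theorem 1.1), this holds if and only if $W$ is the sum of a torsion coset and the image of a constant subvariety of the $\Kb/k$-trace.

By Poincar\'e's reducibility theorem, there is an isogeny $A_0\times A_1\to A$ with $A_0$ constant and $A_1$ of trivial trace. The two factors have no common isogeny factor, so abelian subvarieties of $A_0\times A_1$ are products. Hence the subvarieties of height $0$ in $A_0\times A_1$ are the products
\begin{equation}\label{product}
W_0\times(C+\tau),
\end{equation}
where $W_0\subset A_0$ is constant, $C\subset A_1$ is an abelian subvariety and $\tau$ is a torsion point.
\end{art}

\begin{art}\rm\label{skeleton}
Let $C$ be an abelian variety and let $v$ be a place. The canonical probability measure of $C_v^{\rm an}$ is the Haar measure of the skeleton, which is a real torus. It is the limit measure of every generic net of torsion points (\cite{Gu2}, Theorem 1.3, and \cite{Gu3}). A surjective homomorphism preserves such nets. Therefore it maps the canonical measure to the canonical measure.
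\end{art}

\begin{lem}\label{mixed}
If $\hat h_L(W)=0$, then $(\Mb\cdot\Lb^w\cdot W)=0$ for every rigidified line bundle $M$ on $A$.
\end{lem}

\proof For large $R$, the bundles $R\Lb\pm\Mb$ are ample and semipositive. By \ref{canonical}, their essential minima on $W$ are at most $0$. By \eqref{FI}, the polynomials $((R\Lb\pm\Mb)^{w+1}\cdot W)$ are at most $0$ for large $R$. Their coefficient at $R^{w+1}$ is $0$, and their coefficients at $R^w$ are $\pm(w+1)(\Mb\cdot\Lb^w\cdot W)$. \qed

\begin{lem}\label{fibre}
Let $a\in A(\Kb)$ with $\hat h_L(a)=0$. Then $\pi^{-1}(a)$ has points of arbitrarily small height. If $a$ is torsion, then it has a point of height $0$.
\end{lem}

\proof For a non-zero vector $z$ in a fibre of a rigidified line bundle $M$, let $\ell(z):=\sum_v\mu(v)|\log\|z\|_v|$. We need vectors in $M(a)$ with small $\ell$. Extracting an $m$-th root over $\Kb$ divides $\ell$ by $m$. Hence we may assume that $M$ is even or odd.

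Write $M=L_1-L_2$ with $L_1,L_2$ very ample and fix bases of their global sections. A member $\sigma$ of these bases satisfies $\log\|\sigma\|_v\leq c_v$, where $c_v\geq 0$ is zero for almost all $v$. If $\sigma$ is a section of $L_i$ with $\sigma(b)\neq 0$, then $\ell(\sigma(b))\leq\hat h_{L_i}(b)+2\sum_v\mu(v)c_v$. We conclude that $M(ma)$ contains a vector with $\ell$ bounded independently of $m$. Since $M(ma)$ is isometric to $M(a)^{\otimes m^2}$ or to $M(a)^{\otimes m}$, the first claim follows by extracting roots. If $ma=0$, then we use the rigidification of $M(0)$. \qed

\section{Chow coordinates}

In this section, $Z$ is an irreducible closed subvariety of $E$ and $W$ is the closure of $\pi(Z)$. Let $w:=\dim(W)$, let $F$ be the function field of $W$ and let $e$ be the dimension of the generic fibre $Z_F$. We assume $r\geq 1$.

\begin{Def}\rm\label{unitary}
Let $\widetilde W$ be the normalization of $W$ and let $\nu_v:=c_1(\Lb_v)^{\wedge w}$ on $\widetilde W_v^{\rm an}$. Let $M$ be a rigidified line bundle on $A$. A non-zero rational section $s$ of $M$ on $W$ is called {\it unitary} if
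\begin{itemize}
\item[(a)] every component of $\Div(s)$ on $\widetilde W$ maps to a subvariety of height $0$ in $A$;
\item[(b)] for every place $v$, we have $\|s\|_v=1$ almost everywhere with respect to $\nu_v$.
\end{itemize}
Products and quotients of unitary sections are unitary.
\end{Def}

\begin{art}\rm\label{tautological}
Let $V:=O_A\oplus M_{\chi_1}\oplus\dots\oplus M_{\chi_r}$ with the maximum of the canonical norms. We embed $E$ into the bundle $\pdop(V)$ of lines in $V$ by $x\mapsto[1:x^{\chi_1}:\dots:x^{\chi_r}]$, and we denote the closure of $Z$ by $\overline Z$. Let $\Hb$ be the dual of the tautological subbundle, with the induced metric. For $x\in E(\Kb)$, we have
\begin{equation}\label{hH}
0\leq h_{\Hb}(x)=\sum_v\mu(v)\log\max\bigl(1,\|x^{\chi_1}\|_v,\dots,\|x^{\chi_r}\|_v\bigr)\leq\hat h(x).
\end{equation}

For large $R$, all summands of $V^\vee\otimes L^{\otimes R}$ are ample and semipositive. It follows that $\Hb+R\pi^*\Lb$ is ample and semipositive. For algebraic metrics, this holds because a sum of nef line bundles is nef. For $m$-th roots of algebraic metrics, we pull back by the morphism which raises all coordinates to the $m$-th power. The general case follows by uniform approximation.
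\end{art}

\begin{art}\rm\label{chow}
Let $D$ be the degree of $\overline Z_F$ in $\pdop(V)_F$. Its Chow form is a non-zero rational section of
$$({\rm Sym}^DV)^{\otimes(e+1)}=\bigoplus_\alpha M_{\chi(\alpha)}$$
on $W$, unique up to $F^\times$. Here $\alpha$ ranges over the monomials and $\chi(\alpha)$ is the weight of $\alpha$ under $T$. The components $a_\alpha$ are the {\it Chow coordinates}.

Let $W'\to\widetilde W$ be a normal projective modification on which $[a_\alpha]$ defines a morphism to $\pdop(\bigoplus M_{\chi(\alpha)})$. Let $\Nb$ be the pull-back of the dual tautological bundle, again with the maximum norm. As above, $\Nb+R\Lb$ is semipositive for large $R$.
\end{art}

The next lemma is a metrized form of the classical relation between degrees and Chow forms (see \cite{Mu}, \S 2).

\begin{lem}\label{chowformula}
We have $(\Hb^{e+1}\cdot\pi^*\Lb^w\cdot\overline Z)=(\Nb\cdot\Lb^w\cdot W')$.
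\end{lem}

\proof We approximate the semipositive metrics of $L$ and of the $RL-M_{\chi_i}$. By \ref{heights} and \ref{tautological}, we may thus assume that all metrics are roots of algebraic metrics. They are given by vertical $\mathbb Q$-Cartier divisors added to line bundles on a model. We adjoin roots of finitely many local equations to $F$ and normalize. This multiplies both sides by the same degree and makes the metrics algebraic. Both sides are additive in the cycle $\overline Z_F$.

We may therefore assume that we have a normal model $\Wcal$ over $B$, a model $\Vcal$ of $V$ on $\Wcal$ and an integral $\Zcal\subset\pdop(\Vcal)$. After blowing up, the Chow form spans a subbundle $\Ncal^{-1}$ of $({\rm Sym}^D\Vcal)^{\otimes(e+1)}$. Let $\xi$ be the tautological divisor class on $\pdop(\Vcal)$. By the projection formula, it is enough to prove
\begin{equation}\label{push}
\pi_*(\xi^{e+1}.\Zcal)=c_1(\Ncal).\Wcal.
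\end{equation}

Let $Q\to\Wcal$ parametrize $(e+1)$-tuples of hyperplanes in the fibres of $\pdop(\Vcal)$, with tautological classes $\eta_0,\dots,\eta_e$. The incidence variety in $\Zcal\times_\Wcal Q$ is a product of projective bundles over $\Zcal$. It is integral and has class $\prod_j(\xi+\eta_j)$. Its push-forward to $Q$ is the divisor of the Chow form, viewed as a section of $\Ncal\otimes O(D,\dots,D)$. Indeed, the two cycles agree over the generic point of $\Wcal$, and all their components dominate $\Wcal$. Comparing classes, we get
$$\pi_*(\xi^{e+1}.\Zcal)+D\sum_j\eta_j=c_1(\Ncal)+D\sum_j\eta_j$$
on $Q$. Since pull-back of cycle classes from $\Wcal$ to $Q$ is injective, \eqref{push} follows. \qed

\begin{prop}\label{ratios}
If $Z$ has dense small points, then the quotient of any two non-zero Chow coordinates is unitary.
\end{prop}

\proof Clearly, $W$ has dense small points and hence $\hat h_L(W)=0$. By \eqref{hH} and \eqref{FI}, we have
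$$\bigl((\Hb+R\pi^*\Lb)^{e+w+1}\cdot\overline Z\bigr)\leq 0$$
for all large $R$. By the projection formula, the coefficient of $R^j$ vanishes for $j>w+1$, and for $j=w+1$ it is a multiple of $\hat h_L(W)=0$. Hence the coefficient of $R^w$ is at most $0$. Lemma \ref{chowformula} and Lemma \ref{mixed} now give
\begin{equation}\label{upper}
\bigl((\Nb+\Mb_{\chi(\alpha)})\cdot\Lb^w\cdot W'\bigr)\leq 0
\end{equation}
for every $\alpha$.

Suppose that $a_\alpha\neq 0$. The projection $N^{-1}\to M_{\chi(\alpha)}$ is a non-zero global section $t_\alpha$ of $N+M_{\chi(\alpha)}$ on $W'$, and
$$\|t_\alpha\|_v=\|a_\alpha\|_v/\max_\beta\|a_\beta\|_v\leq 1$$
at all places. We claim that for every $v$, the left hand side of \eqref{upper} is at least
\begin{equation}\label{lower}
(\Lb^w\cdot\Div(t_\alpha))+\mu(v)\int_{(W')_v^{\rm an}}\min(1,-\log\|t_\alpha\|_v)\,c_1(\Lb_v)^{\wedge w}.
\end{equation}
For the approximating metrics from the proof of Lemma \ref{chowformula}, the section $t_\alpha$ still has norm at most $1$. Its divisor on a model is then effective, and the claim follows by separating the horizontal part from the vertical part. The integrand in \eqref{lower} is continuous and converges uniformly along the approximation. This proves the claim.

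Both terms of \eqref{lower} are non-negative, and so both vanish. Therefore every component of $\Div(t_\alpha)$ which is not contracted in $W$ has an image of height $0$, and $\|t_\alpha\|_v=1$ almost everywhere. Since $a_\alpha/a_\beta=t_\alpha/t_\beta$, the proposition follows. \qed

\section{Unitary sections}

We determine the unitary sections on the subvarieties \eqref{product}. Condition (a) of Definition \ref{unitary} still allows zeros and poles along torsion cosets of codimension $1$. We will exclude them at places of bad reduction.

\begin{art}\rm\label{tate}
Let $G$ be an elliptic curve with $j(G)\notin k$ and let $v$ be a place of $\Kb$ with $|j(G)|_v>1$. Then $G$ is a Tate curve at $v$, and we have the tropicalization $\val_v:G_v^{\rm an}\to\rdop/\zdop$. It identifies the skeleton with $\rdop/\zdop$ and maps $G[n](\Kb)$ onto $\frac1n\zdop/\zdop$.

Up to an additive constant and a positive factor, the N\'eron function of a divisor $\sum n_\tau[\tau]$ is given on the skeleton by
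\begin{equation}\label{bernoulli}
u\mapsto\sum_\tau n_\tau B_2(u-\val_v(\tau)),
\end{equation}
where $B_2$ is the periodic second Bernoulli polynomial (\cite{Si}, Theorem VI.4.2).
\end{art}

\begin{lem}\label{elliptic}
Let $\sum n_\tau[\tau]$ be a divisor supported in the torsion points of $G$. If its N\'eron function is constant on the skeleton at all places $v$ as above, then the divisor is $0$.
\end{lem}

\proof Choose $n$ such that the support is contained in $G[n](\Kb)$. All Fourier coefficients of $B_2$ of index $m\neq 0$ are non-zero. Hence \eqref{bernoulli} gives
$$\sum_\tau n_\tau\exp(2\pi i\,m\,\val_v(\tau))=0$$
for all $v$ and all $m\neq 0$. By Fourier inversion, it is enough to show that every homomorphism $G[n](\Kb)\to\rdop/\zdop$ has the form $m\,\val_v$.

We may define $G$ over $k(j)$, where $j=j(G)$. Every place of $\overline{k(j)}$ over $j=\infty$ is induced by a place of $\Kb$. To see this, consider the corresponding point on a finite cover of the $j$-line and a function with a pole only at this point. This function has a pole along some prime divisor of a normal finite cover of $B$.

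Let $n'$ be the largest divisor of $n$ which is invertible in $k$. By Igusa's theorem \cite{Ig}, the Galois group of $k(j)$ acts on $G[n']$ through a group which, together with $-1$, generates ${\rm SL}_2(\zdop/n'\zdop)$. Thus every character of order $n'$ of $G[n']$ is the restriction of some $\pm\val_v$. Every character of $G[n']$ is a multiple of one of order $n'$. In characteristic $p$, the $p$-primary part of $G[n](\Kb)$ is cyclic and every $\val_v$ is injective on it. We conclude by the Chinese remainder theorem. \qed

\begin{lem}\label{nozeros}
Let $C$ be an abelian variety of trivial trace and let $s$ be a non-zero rational section of a canonically metrized line bundle on $C$. Suppose that the components of $\Div(s)$ are torsion cosets and that, for every $v$, the function $\|s\|_v$ is constant almost everywhere for the canonical measure. Then $\Div(s)=0$.
\end{lem}

\proof We write $\Div(s)=\sum_ip_i^*D_i$. Here the $p_i:C\to G_i$ are the quotients by distinct abelian subvarieties of codimension $1$, and $D_i$ is supported in torsion points. Since the trace of $C$ is trivial, we have $j(G_i)\notin k$.

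Let $\lambda_{i,v}$ be the N\'eron function of $D_i$. By \ref{canonical}, the function $-\log\|s\|_v$ differs from $\sum_i\lambda_{i,v}\circ p_i$ by a constant. For $i\neq l$, the homomorphism $(p_i,p_l):C\to G_i\times G_l$ is surjective. By \ref{skeleton}, the bounded functions $\lambda_{i,v}\circ p_i$ on the skeleton are therefore pairwise independent with respect to the canonical measure. The variance of their sum is $0$ and it is the sum of their variances. Hence every $\lambda_{i,v}$ is constant on the skeleton of $G_i$, and Lemma \ref{elliptic} gives $D_i=0$. \qed

\begin{art}\rm\label{iota}
Let $A=A_0\times A_1$ be as in \ref{XY}, let $L=L_0\boxtimes L_1$ with $L_0$ constant, and let $W=W_0\times(C+\tau)$. We choose $w_0\in W_0(k)$ and we denote by $A_0'$ the abelian subvariety generated by $W_0-w_0$. We consider the closed immersion
$$\iota:A_0'\times C\to A,\qquad (a,c)\mapsto(a+w_0,c+\tau),$$
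and the projection $p:A_0'\times C\to A_0'$. Using $\iota$, we view $W_0$ as a generating subvariety of $A_0'$ and we identify $W$ with $W_0\times C$.
\end{art}

\begin{prop}\label{constant}
Let $s$ be a unitary section of $M$ on $W$. Then there is a line bundle $N$ on $A_0'$ over $k$ and an isomorphism $\iota^*M\cong p^*N$ with the following properties:
\begin{itemize}
\item[(a)] It is an isometry at all places for the constant metric on $N$.
\item[(b)] It identifies $s$ with the pull-back of a rational section of $N|_{W_0}$ defined over $k$.
\end{itemize}
In particular, the unitary rational functions on $W$ are contained in $k(W_0)$.
\end{prop}

\proof Let $\widetilde W_0$ be the normalization of $W_0$. By \eqref{product}, we have
$$\Div(s)=D_0\times C+\widetilde W_0\times D_1,$$
where $D_0$ is constant and the components of $D_1$ are torsion cosets. Since there is no non-zero homomorphism $A_0'\to C^\vee$, we have $\iota^*M=M_0\boxtimes M_1$. Restricting to general fibres of the two projections, we get rational sections $s_0$ of $M_0$ on $\widetilde W_0$ and $s_1$ of $M_1$ with divisors $D_0$ and $D_1$. After scaling, $s=s_0\boxtimes s_1$.

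The push-forwards of $\nu_v$ to the two factors are positive multiples of their canonical measures. This follows from the projection formula on product models. The canonical measure of $\widetilde W_0$ is concentrated in the point $\xi_v$ which reduces to the generic point of the constant model. Hence $\|s_0\|_v$ is constant almost everywhere, and so is $\|s_1\|_v$. By Lemma \ref{nozeros}, the section $s_1$ trivializes $M_1$.

The N\'eron--Severi group does not change when we pass from $k$ to $\Kb$. Hence $M_0$ is the sum of a constant line bundle and a point $y\in(A_0')^\vee(\Kb)$. On $\widetilde W_0$, the line bundle $M_0\cong O(D_0)$ is constant, so the image of $y$ in ${\rm Pic}(\widetilde W_0)$ is a $k$-point. Since $W_0$ generates $A_0'$, the homomorphism $(A_0')^\vee\to{\rm Pic}(\widetilde W_0)$ has finite kernel. It is defined over $k$, and we conclude that $y$ is a $k$-point.

Thus $M_0$ is a constant line bundle $N$. As $D_0$ is constant, we may choose the isomorphism $\iota^*M\cong p^*N$ such that (b) holds. By \ref{canonical}, the two metrics differ at $v$ by a constant factor. A non-zero rational section defined over $k$ has norm $1$ at $\xi_v$ for the constant metric. Since $s$ is unitary, the factor is $1$. This proves (a).

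If $M=O_A$, then $N$ is trivial and the isomorphism is multiplication by an element of $\Kb$ of absolute value $1$ at all places. Such an element is in $k$. \qed

\section{Proof of the main theorem}

\noindent{\bf Proof of Theorem \ref{main}:\:}
Suppose first that $Z$ is special, and let $E':=E/T'$. We use the point given in (iii) as the base point of $E_0$. The morphism $\varphi$ lies over the composition of a homomorphism with the translation by a point of height $0$. For every character $\chi$ of $T/T'$, it identifies the pull-back of $M_\chi$ with a constant line bundle. By \ref{canonical}, this is an isometry up to a constant at every place, and evaluation at the base point shows that the constants are $1$. Hence all points of $\varphi(Z_0(k)\times C_{\rm tors})$ have height $0$.

It remains to show that the fibre of $E\to E'$ over a point $y$ of height $0$ has dense small points. Below, $c$ denotes constants independent of $\ve$. By Lemma \ref{fibre}, there is $x\in E(\Kb)$ with $\hat h(x)\leq\ve$ which lies over the same point of $A$ as $y$. The image of $x$ in $E'$ differs from $y$ by an element of $T/T'$ of Weil height at most $c\ve$. We lift this element to a point $t$ of a subtorus of $T$ which maps isogenously onto $T/T'$. Then $T'(k)\,t\,x$ is dense in the fibre over $y$ and consists of points of height at most $c\ve$.

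\vspace{2mm}
Conversely, suppose that $Z$ has dense small points. We pull back $E$ by an isogeny $A_0\times A_1\to A$ as in \ref{XY}. Some component of the preimage of $Z$ has dense small points and maps onto $Z$. If it is special, then so is $Z$. Hence we may assume $A=A_0\times A_1$. Then the closure $W$ of $\pi(Z)$ has the form \eqref{product}, and we use the notation of \ref{iota}. For $T=1$, there is nothing more to prove.

Let $\Gamma$ be the group of characters $\chi$ of $T$ for which $M_\chi$ has a unitary section on $W$. Let $T'\subset T$ be the closed subgroup scheme such that $\Gamma$ is the character group of $T/T'$. By Proposition \ref{ratios}, the weights of the non-zero Chow coordinates of $Z$ are congruent modulo $\Gamma$. Hence every point of $T'$ multiplies the Chow form by a scalar, and so it preserves $Z$. We conclude that $Z$ is the preimage of a closed subvariety $Z'$ of $E'=E/T'$. Clearly, $Z'$ has dense small points. If $\Gamma=0$, then $Z'=W$ and we are done.

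Otherwise, let $\gamma_1,\dots,\gamma_l$ be a basis of $\Gamma$ and let $s_i$ be a unitary section of $M_{\gamma_i}$. Proposition \ref{constant} gives constant line bundles $N_1,\dots,N_l$ on $A_0'$. They define a constant $T/T'$-torsor $E_0$ and an equivariant closed immersion
$$\varphi:E_0\times C\cong\iota^*E'\to E'.$$
By Proposition \ref{constant}(a), the points of $E_0(k)\times\{0\}$ are mapped to points of height $0$.

The sections $s_1,\dots,s_l$ identify the generic fibre of $E'$ over $W$ with $\Gm^l$ over $F$. By Proposition \ref{constant}(b), this comes from a trivialization of $E_0$ over $k(W_0)$. We write the Chow coordinates of $Z'$ as $a_\alpha=b_\alpha s^{\chi(\alpha)}$, where $b_\alpha\in F$ and $s^{\chi(\alpha)}$ is a monomial in the $s_i$. Then the $b_\alpha$ are the usual Chow coordinates of $Z'_F\subset\Gm^l\subset\pdop^l$.

We apply Proposition \ref{ratios} to $Z'$. It shows that the quotients of the non-zero $b_\alpha$ are unitary functions. By Proposition \ref{constant}, they lie in $k(W_0)$. Hence the closed subset $Z'_F$ of $\Gm^l$ is cut out by equations over $k(W_0)$. These equations define an irreducible closed subset of the generic fibre of $E_0$ over $W_0$. Its closure $Z_0$ in $E_0$ satisfies $Z'=\varphi(Z_0\times C)$, and so $Z$ is special. \qed

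\begin{cor}\label{orthogonal}
Suppose that $A$ has trivial trace and that $M_\chi$ is non-trivial for all $\chi\neq 0$. Let $Z$ be an irreducible closed subvariety of $E\times\Gm^n$ which dominates $A$ and has dense small points. Then $Z=E\times Z_0$ for a constant $Z_0\subset\Gm^n$.
\end{cor}

\proof We use the proof above with $W=C=A$. By Proposition \ref{constant}, a line bundle with a unitary section is trivial. Hence $\Gamma$ is the character group of $\Gm^n$ and we may take $s_i=1$. \qed

\section{Dynamical systems}

\noindent{\bf Proof of Theorem \ref{dyn}:\:}
Let $L_X$ be ample with $\Phi^*L_X\cong L_X^{\otimes q}$. For the first claim, it is enough to show that the canonical height $\hat h_\Phi$ satisfies
\begin{equation}\label{compare}
c^{-1}\hat h\leq\hat h_\Phi\leq c\,\hat h
\end{equation}
on $E(\Kb)$ for some $c>0$. We may replace $\Phi$ by an iterate.

Every morphism from a torus to $A$ is constant, and every morphism of tori is a translated homomorphism. Hence $\Phi$ lies over a homomorphism $\phi$ of $A$ and is equivariant for a homomorphism $\rho$ of $T$. Since $\Phi$ is finite, both are isogenies. Thus $\Phi:E\to E$ is finite and $\Phi^{-1}(E)=E$. After iteration, the pull-back of every boundary prime divisor is a multiple of itself, and comparing degrees shows that the multiple is $q$. So $\rho$ is multiplication by $q$ on all rays of the fan, i.e. $\rho(t)=t^q$. As $\Phi$ fixes the base point, it induces isometries $\phi^*M_\chi\cong M_\chi^{\otimes q}$. Therefore $\Phi$ multiplies the second summand of $\hat h$ by $q$.

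The automorphism $q^{-1}\Phi^*$ of the real N\'eron--Severi space preserves the nef cone and fixes an interior point. Hence it generates a bounded group. It follows that $c^{-1}L\leq q^{-n}(\phi^n)^*L\leq cL$ for all $n$, and we get
$$c^{-1}\hat h\leq q^{-n}\hat h\circ\Phi^n\leq c\,\hat h.$$

Let $\Delta$ be the polytope of an ample divisor on $P$, with $0$ in its interior. For large $R$, the function
$$R\,\hat h_L(\pi(x))+\sum_v\mu(v)\max_{\chi\in\Delta}\log\|x^\chi\|_v$$
is a Weil height for an ample line bundle on $X$. It is bounded above and below by positive multiples of $\hat h$. Any two ample heights are comparable up to bounded functions, and Tate's limit now gives \eqref{compare}.

Let $k=\overline{\mathbb F}_p$. By Northcott's theorem, the points of height $0$ are the preperiodic points, and on $A$ they are the torsion points. By the last claim of Lemma \ref{fibre}, we may then take $\ve=0$ in the first part of the proof of Theorem \ref{main}. Hence the preperiodic points are dense in every special subvariety. \qed

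\begin{art}\rm\label{GV}
We recall the definitions of Gauthier--Vigny (\cite{GV}, \S 1). Let $\Psi$ be a polarized endomorphism of $X$. An irreducible subvariety $Z$ {\it comes from an isotrivial factor} of $\Psi$ if there are
\begin{itemize}
\item a subvariety $V$ and $l\geq 1$ with $\Psi^l(V)=V$,
\item an isotrivial polarized endomorphism $g$ of a variety $Y$ and a dominant rational map $p:V\dashrightarrow Y$ with $p\circ\Psi^l=g\circ p$,
\item an isotrivial subvariety $Y'$ of $Y$ and $N\geq 1$ with $\Psi^N(Z)=p^{-1}(Y')$.
\end{itemize}
The subvariety $Z$ is {\it $\Phi$-special} if there are $n\geq 1$, a polarized endomorphism $\Psi$ of $X$ and a subvariety $X'\supset Z$ with $\Phi^n(X')=\Psi(X')=X'$ such that $\Phi^n$ and $\Psi$ commute on $X'$, and $Z$ is either preperiodic for $\Psi$ or comes from an isotrivial factor of $\Psi$.
\end{art}

\begin{art}\rm\label{graph}
Let $p:X\dashrightarrow Y$ be an isotrivial factor of $\Psi$. We may assume that $Y\subset\pdop^n$ and $g$ are constant and that $Y$ meets $\Gm^n$. We choose the embedding by a power of the polarization. Then $g$ multiplies the Weil height $h$ by a number greater than $1$.

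Some dense subset of the graph of $p$ has bounded height. Its iterated preimages show that $\{x\mid\hat h_\Psi(x)+h(p(x))<\ve\}$ is dense in $X$ for every $\ve>0$.
\end{art}

\begin{art}\rm\label{gauss}
From now on, $k=\cdop$ and $G$ is an elliptic curve with $j(G)\notin k$. The ring $\zdop[i]$ acts on $S:=G\times G$ by $i(x,y)=(-y,x)$. Let
$$\Theta:=\{0\}\times G+G\times\{0\}$$
and let $\theta$ be the canonical section of $L_S:=O(\Theta)$. By the theorem of the cube, $\beta^*L_S\cong L_S^{\otimes|\beta|^2}$ for all $\beta\in\zdop[i]$. No positive power of $2+i$ is real up to a unit.
\end{art}

\noindent{\bf Proof of Theorem \ref{counter}(a):\:}
Let $\pi:X\to S$ be the $\pdop^1$-bundle obtained by adding a divisor $D_\infty$ at infinity to the total space of $L_S$. Let $\phi:=2+i$. Using $\phi^*L_S\cong L_S^{\otimes 5}$, we define
$$\Phi(a,z):=(\phi(a),z^5+\theta(a)^5).$$
This is an endomorphism of $X$, polarized by $D_\infty+R\pi^*L_S$ for large $R$. Let $W:=G\times\{0\}$ and $Z:=\pi^{-1}(W)$. The fibres over torsion points are preperiodic curves, so the preperiodic points are dense in $Z$.

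Suppose that $Z$ is $\Phi$-special. The elliptic curves $\phi^m(W)$ are pairwise distinct, so $X'=X$. The endomorphism $\Psi$ lies over a morphism $\psi$ of $S$ which commutes with $\phi^n$. Its linear part $\beta\in{\rm End}(S)=M_2(\zdop)$ commutes with $(2+i)^n$ and hence lies in $\zdop[i]$. It is not a unit because $\Psi$ is polarized. The translation part of $\psi$ is fixed by $\phi^n$ and hence is torsion.

We claim that $\beta$ is a power of $2+i$ up to a unit. Let $a$ be a periodic point of $\phi$ with $\psi^j(a)=0$ for some $j\geq 1$. Let $m\geq 3$ be a common multiple of $n$ and of the period of $a$, and let $f$ be the polynomial induced by $\Phi^m$ on $\pi^{-1}(a)$. Since $\theta(0)=0$, the finite map $\Psi^j:\pi^{-1}(a)\to\pi^{-1}(0)$ semiconjugates $f$ to $z\mapsto z^{5^m}$. The preimage of $\{0,\infty\}$ is a finite set with at least two points which is totally invariant under $f$. Hence $f$ is conjugate to a power map and has only one finite critical point. By the chain rule, this forces $\theta(a)=\theta(\phi(a))=0$. Since $\phi(x,y)=(2x-y,x+2y)$, we deduce $2a=0$.

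Write $\beta=\beta'(2+i)^u$ with $\beta'$ prime to $2+i$. The finite set $\psi^{-j}(0)$ is stable under $\phi^n$, so it contains a periodic point $a$. Since $\phi$ permutes $\ker(\beta')^j$, the whole coset $a+\ker(\beta')^j$ consists of periodic points in $\psi^{-j}(0)$. By the above, it has at most $16$ elements. This holds for all $j$, so $\beta'$ is a unit and the claim is proved.

It follows that the curves $\psi^j(W)$ are translates of elliptic curves of which only finitely many agree with any given one. In particular, $Z$ is not preperiodic for $\Psi$. So it comes from an isotrivial factor, and $V=X$ because $Z$ is a divisor with an infinite orbit. Then $Y'\neq Y$.

By \ref{graph}, the image of $(\pi,p):X\dashrightarrow S\times Y$ has dense small points. Corollary \ref{orthogonal} with $T=1$ shows that this map is dominant. Hence $Y$ is a curve, $Y'$ is finite and $(\pi,p)$ is generically finite. On the other hand, it maps the surface $\Psi^{N+jl}(Z)$ into the curve $\psi^{N+jl}(W)\times g^j(Y')$ for every $j$. This is impossible, as a generically finite rational map contracts only finitely many divisors. \qed

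\vspace{3mm}
\noindent{\bf Proof of Theorem \ref{counter}(b):\:}
Let $A:=S\times S$, $\phi:=(2+i,2-i)$ and $M:=L_S\boxtimes L_S^{-1}$. We have a rigidified isomorphism $\phi^*M\cong M^{\otimes 5}$. Let $E$ be the $\Gm$-torsor of $M$ and let $X:=E\times^{\Gm}\pdop^1$. Then
$$\Phi(a,z):=(\phi(a),z^5)$$
is a polarized endomorphism of the fivefold $X$. On the diagonal $\Delta$ of $A$, the line bundle $M$ has a rigidified trivialization $\sigma$, which has norm $1$ at all places. We consider the surface
$$Z:=\{(a,2\sigma(a))\mid a\in\Delta\}.$$
Its points over torsion points have height $0$, so $Z$ has dense small points.

A preperiodic point of $E$ lies over a torsion point $a$, say $ma=0$. For such a point, we use the isomorphism $M(a)^{\otimes m^2}\cong M(0)=\Kb$ to view $z^{m^2}$ as a number. This number is raised to the fifth power by $\Phi$. It is $2^{m^2}$ for a point of $Z$. Hence $Z$ contains no preperiodic point.

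The abelian surfaces $\phi^j(\Delta)$ are pairwise distinct, and any two of them generate $A$. Some component $Z'$ of the closure of the orbit of $Z$ contains infinitely many $\Phi^j(Z)$. It has dense small points, and its image in $A$ contains $0$. By \eqref{product}, this image is an abelian subvariety and hence equal to $A$. No non-zero power of $M$ is trivial. Corollary \ref{orthogonal} with $n=0$ gives $Z'=X$, so the orbit of $Z$ is dense.

Finally, let $p:X\dashrightarrow Y$ be an isotrivial factor of an iterate of $\Phi$. By \ref{graph} and \eqref{compare}, the graph of $p$ in $E\times\Gm^n$ has dense small points. By Corollary \ref{orthogonal}, it is a product. Hence $Y$ is a point. \qed

\end{document}
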